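# The horizontal and vertical distribution of the zeros of ζ′(s)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that $\zeta^{(k)}$ has asymptotically $kT/(2\pi x)$ zeros up to height $T$ with real part greater than $\frac12+x$, whenever $x\to0$ and $x\log T\to\infty$. For $k=1$ this establishes a random matrix conjecture in its full range, and it shows that the zeros of $\zeta'$ cluster at the critical line on exactly the scale $1/\log T$. We also prove, unconditionally, a central limit theorem for the error term in the counting function of the zeros of $\zeta'$. Its variance is $3-\sqrt2\log(1+\sqrt2)$ times the variance in Selberg's theorem for $\zeta$. Under the GUE hypothesis we prove Soundararajan's conjecture on the limiting horizontal distribution.

## 1. Introduction

By Speiser's theorem, the Riemann Hypothesis (RH) is equivalent to the absence of zeros of $\zeta'$ in $0<\sigma<\frac12$. Levinson's method rests on a quantitative form of this fact. We study how far the zeros $\beta'+i\gamma'$ of $\zeta'$ lie from the critical line, and how regularly they are spread along it.

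Let $N_1(T)$ count the zeros of $\zeta'$ with $0<\gamma'\le T$. Let $N_k(\sigma,T)$ count the zeros of $\zeta^{(k)}$ with real part greater than $\sigma$ and imaginary part in $(0,T]$. Zeros are counted with multiplicity.

### Horizontal distribution

Let $m^-(\nu)$ and $m^+(\nu)$ be the lower and upper limits, as $T\to\infty$, of
$$\frac1{N_1(T)}\#\Big\{0<\gamma'\le T:\ \beta'\le\frac12+\frac{\nu}{\log T}\Big\}.$$
Soundararajan [So] conjectured that $m^-=m^+$, and that this function is continuous, is positive for $\nu>0$, and tends to $1$. Mezzadri's work on random matrices [Me] leads to the conjecture, stated in [Le1, §1], that
$$N_1(\tfrac12+x,T)\sim\frac{T}{2\pi x}\qquad\text{whenever } x\to0,\quad x\log T\to\infty. \tag{1.1}$$

The best previous results known to us are the following.

- Levinson and Montgomery [LM] proved that almost all zeros lie within $w(T)\log\log T/\log T$ of the line, for any $w(T)\to\infty$. Conrey and Ghosh [CG] obtained $w(T)/\log T$ on the left of the line.
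- Soundararajan proved on RH that $m^-(\nu)>0$ for $\nu\ge2.6$. Zhang [Zh] proved unconditionally that $m^-(\nu)>0$ for large $\nu$.
- Following Guo [Gu], Lester [Le1] proved (1.1) for $(\log\log T)^2(\log T)^{-1/3}\le 2x\le(\log\log T)^{-2}$. Only a proportion $O((\log T)^{-2/3})$ of the zeros lie this far from the line.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for each fixed $k\ge1$ and uniformly for $1/\log T\le x\le1$,*
$$N_k(\tfrac12+x,T)=\frac{kT}{2\pi x}\Big(1+O_k\big((x\log T)^{-c}+x^c\big)\Big).$$

This proves (1.1). It also applies when $x\log T$ is a large constant.

**Corollary.** *As $\nu\to\infty$,*
$$m^\pm(\nu)=1-\frac1\nu+O(\nu^{-1-c}),\qquad m^\pm(-\nu)\ll_A\nu^{-A}.$$
*Thus almost all zeros of $\zeta'$ lie within $w(T)/\log T$ of the critical line if $w(T)\to\infty$, and this fails for bounded $w$.*

### Vertical distribution

Put
$$E_1(t)=N_1(t)-\frac t{2\pi}\log\frac t{4\pi e}.$$
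Berndt [Be] proved $E_1(T)\ll\log T$. On RH, Akatsuka [Ak] obtained $O(\log T/\sqrt{\log\log T})$ and Ge [Ge] obtained $O(\log T/\log\log T)$; see [GS] for higher derivatives.

The corresponding error term for $\zeta$ is $S(t)=\pi^{-1}\arg\zeta(\frac12+it)$, up to $O(1)$. Selberg [Se] showed that it is asymptotically Gaussian with variance $(2\pi^2)^{-1}\log\log T$. We know of no earlier result on the distribution of $E_1$.

**Theorem 2.** *Let $\kappa=2-\sqrt2\log(1+\sqrt2)=0.7535\ldots$, and let $t$ be uniform in $[T,2T]$. As $T\to\infty$,*
$$\frac{\big(S(t),\ E_1(t)-S(t)\big)}{\sqrt{(2\pi^2)^{-1}\log\log T}}\longrightarrow(\mathcal N_1,\sqrt\kappa\,\mathcal N_2)$$
*in distribution and with all mixed moments, where $\mathcal N_1,\mathcal N_2$ are independent standard normal variables. In particular $E_1$ is asymptotically Gaussian, and*
$$\int_0^TE_1(t)^2\,dt\sim\frac{3-\sqrt2\log(1+\sqrt2)}{2\pi^2}\,T\log\log T.$$

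The proof also shows that $\arg(-2^s\zeta'(s))$ at $s=\frac12+it$, defined by continuous variation from $+\infty$, is asymptotically Gaussian with variance $(\frac12+2\kappa)\log\log T$. Stopple [St] asked about the distribution of $\arg\zeta'$ on the critical line.

### Two conditional results

Theorems 1 and 2 and the Corollary are unconditional. For bounded $\nu$, the distribution depends on the spacings of the zeros $\rho=\beta+i\gamma$ of $\zeta$; see [Zh, Ra, D+] for small $\nu$.

By the *GUE hypothesis* we mean that, for $t$ uniform in $[T,2T]$, the point process $\{(\rho-\frac12-it)\log T\}$ converges in distribution to $2\pi i$ times the sine process of intensity one. This follows from RH and the usual conjecture on all correlation functions.

**Theorem 3.** *Assume the GUE hypothesis. Then $m^-=m^+=:m$. The function $m$ is continuous, vanishes for $\nu\le0$, and satisfies $0<m(\nu)<1$ for $\nu>0$. If $p_N$ is the characteristic polynomial of a Haar-distributed matrix in $U(N)$, then*
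$$m(\nu)=\lim_{N\to\infty}\frac1N\,\mathbb E\,\#\{Z:\ p_N'(Z)=0,\ |Z|\ge e^{-\nu/N}\}.$$

Ge [Ge] expected bounds for $S$ to transfer to $E_1$, and proved this on RH up to an extra term $\sqrt{\log T}\log\log T$.

**Theorem 4.** *On RH,*
$$E_1(T)\ll\sup_{T/2\le u\le2T}|S(u)|+\sqrt{\log T\log\log T}.$$

So the bound $S(T)\ll\sqrt{\log T\log\log T}$ conjectured in [FGH] transfers without loss.

### Method

Lester [Le2] showed that $\zeta'/\zeta$ is approximately Gaussian at a single point near the critical line. We couple it with a Gaussian analytic function on many scales at once.

The main difficulty is that rare heights $t$ might carry many zeros. To exclude this we use the fact that a function which is small on a whole disc has many small Taylor coefficients. At distance $\nu/\log T$ from the line, this makes the exceptional probability smaller than any power of $1/\nu$. Jensen's inequality, applied on that same scale, costs only a factor $\nu$. Together these give bounded moments for local zero counts on every scale down to $1/\log T$ (Proposition 6).

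## 2. Preliminaries

Throughout, $T$ is large, $L=\log T$, $t$ is uniform in $[T,2T]$, and $s_t=\frac12+it$. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable. Estimates involving $A$ or $q$ hold for all fixed $A,q\ge1$, and implied constants may depend on $A,q,k$. A probability bound $O(\nu^{-A})$ is vacuous for bounded $\nu$, so in proving one we may assume $\nu$ is large.

Put
$$D_r=\{z:|z-1|\le r\},\qquad |f|_r=\sup_{D_r}|f|,\qquad F_x(z)=-x\frac{\zeta'}{\zeta}(s_t+xz).$$

We use Selberg's density theorem [Ti, Theorem 9.19(C)]:
$$\#\{\rho:\ \beta>\tfrac12+u,\ |\gamma|\le T\}\ll T^{1-u/4}L\qquad(u\ge0).\tag{2.1}$$
The mean value theorem for Dirichlet polynomials [MV] gives
$$\mathbb E\Big|\sum_{p\le P}a_pp^{-it}\Big|^{2n}\ll n!\Big(\sum|a_p|^2\Big)^n\qquad(P^n\le T).\tag{2.2}$$
For a random analytic function on $D_{3/4}$, Cauchy's formula gives
$$\big\||f|_{1/2}\big\|_q\ll\sup_{z\in D_{3/4}}\|f(z)\|_q.\tag{2.3}$$
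The constants in (2.1)–(2.3) are absolute.

### Jensen's inequality

For a closed disc $K$, let $\mathcal V(f;K)$ be the number of zeros of $f$ in $K$, plus the supremum of the absolute change of $\arg f$ along zero-free segments in $K$.

**Lemma 1.** *Let $K\subset K'$ be concentric closed discs whose radii have ratio $1-\delta$. If $f\not\equiv0$ is analytic on $K'$, then*
$$\mathcal V(f;K)\ll\delta^{-3}J,\qquad J=\log\frac{\max_{K'}|f|}{\max_K|f|}.$$

*Proof.* Take $K'$ to be the unit disc and $\max_{K'}|f|=1$. Choose $z_0\in K$ with $|f(z_0)|=e^{-J}$. Each zero in $|z|\le1-\delta/2$ contributes $\gg\delta^2$ to the Poisson–Jensen formula at $z_0$, so there are $O(\delta^{-2}J)$ such zeros.

Divide $f$ by its Blaschke product for the disc $|z|<1-\delta/2$, obtaining $g$. Then $-\log|g|$ is nonnegative and harmonic in this disc, and is at most $J$ at $z_0$. By Harnack's inequality it is $O(J/\delta)$ at $0$, so $g'/g\ll\delta^{-3}J$ on $K$. Finally, the argument of each Blaschke factor changes by at most $2\pi$ along a segment. ∎

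Fix a large $\sigma_*$ such that, for $\sigma\ge\sigma_*$, the first nonzero term in each of the Dirichlet series for $\zeta$, $\zeta^{(k)}$ and $\zeta'/\zeta$ is at least twice the sum of the others in absolute value. Since $|\zeta^{(k)}(\sigma_*+it)|\gg1$, Lemma 1 and polynomial growth in vertical strips give, for every $t\in[T,2T]$,
$$\mathcal V\big(\zeta^{(k)};\{|s-s_t|\le C\}\big)\ll_C L.\tag{2.4}$$

### The Gaussian model

Let $B$ be complex Brownian motion with $\mathbb E|B(v)|^2=v$. For $\Re z>0$ put
$$G(z)=\int_0^\infty\sqrt v\,e^{-vz}\,dB(v),\qquad G_x(z)=xG(xz).$$
This Gaussian analytic function has covariance $\mathbb E\,G(z)\overline{G(w)}=(z+\bar w)^{-2}$. Hence $aG(az+ib)$ has the same law as $G(z)$ for $a>0$ and $b\in\mathbb R$.

Define $H_0=1$ and $H_{k+1}=H_k'-GH_k$. The same recursion with $F_x$ in place of $G$ produces
$$h_{k,x}(z)=x^k\frac{\zeta^{(k)}}{\zeta}(s_t+xz).$$
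By (2.3), $|G|_{1/2}$ has Gaussian tails. So $|H_k|_{1/3}$ has all moments.

**Lemma 2.** *Let $k\ge0$ and $0<\varepsilon<1$.*

(a) *$\mathbb P(|H_k|_{1/4}\le\varepsilon)\ll\varepsilon^A$. Consequently $\log(|H_k|_{1/3}/|H_k|_{1/4})$ and $\mathcal V(H_k;D_{1/4})$ have all moments.*

(b) *For any segment $I\subset D_{1/4}$, $\mathbb P(\min_I|H_k|\le\varepsilon)\ll\varepsilon^{1/2}$.*

(c) *The zeros of $H_k$ have mean density $k/(2\pi(\Re z)^2)$ with respect to area.*

*Proof.* The case $k=0$ is trivial. For $k\ge1$, induction gives
$$H_k^{(j)}=-G^{(k-1+j)}+\text{a polynomial in lower derivatives of }G.$$
Every finite collection of the variables $G^{(j)}(1)$ is a nondegenerate Gaussian vector. So $H_k^{(j)}(1)$ has a bounded conditional density given the derivatives of $G$ at $1$ of order less than $k-1+j$.

If $|H_k|_{1/4}\le\varepsilon$, then $|H_k^{(j)}(1)|\le j!4^j\varepsilon$ for all $j$. The first $n$ of these conditions hold together with probability $O_n(\varepsilon^{2n})$. With Lemma 1, this proves (a).

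For (b), we have $|H_k'|_{1/4}\le\varepsilon^{-1/2}$ outside an event of probability $O(\varepsilon^{1/2})$. If also $\min_I|H_k|\le\varepsilon$, then $|H_k|\le2\varepsilon$ at one of $O(\varepsilon^{-3/2})$ fixed equally spaced points. At each point this has probability $O(\varepsilon^2)$.

For (c), invariance gives $\mathbb E\log|H_k(z)|=\mathbb E\log|H_k(1)|-k\log\Re z$. Apply $(2\pi)^{-1}\Delta$ in the sense of distributions. ∎

## 3. Coupling ζ′/ζ with the model

For $1/L\le x\le4$, write
$$\nu=xL,\qquad X=\exp(L/\sqrt\nu)=\exp(\sqrt\nu/x).$$
Let $\Lambda_X(n)=\Lambda(n)\min\{1,\log(X^2/n)/\log X\}$ for $n<X^2$, and $\Lambda_X(n)=0$ otherwise.

**Lemma 3.** *Outside an event of probability $O(\nu^{-A})$, the following hold.*

(i) *$F_x$ is analytic on $D_{3/4}$, and differs there from $x\sum_n\Lambda_X(n)n^{-s_t-xz}$ by at most $1/\nu$.*

(ii) *$|F_x|_{1/2}\le\sqrt\nu$.*

(iii) *$|\zeta(s)|\le e^{O(\nu)}|\zeta(s_t+x)|$ for $|s-s_t|\le4x$.*

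*Proof.* Call a zero of $\zeta$ exceptional if $\beta>\frac12+x/8$. Put
$$\Sigma_1=\sum_\rho\frac{x^2}{x^2+(t-\gamma)^2},\qquad \Sigma_2=\sum_{\rho\text{ exceptional}}\frac{x^2\,T^{(\beta-1/2)/8}}{x^2+(t-\gamma)^2}.$$
Zeros with $|\gamma|>3T$ contribute $O(T^{-1/2})$ to either sum. Integrating the other terms gives $\mathbb E\Sigma_1\ll\nu$. By (2.1) and partial summation, $\mathbb E\Sigma_2\ll\nu e^{-\nu/64}$. We may therefore assume
$$\Sigma_1\le e^{\sqrt\nu/16},\qquad\Sigma_2\le e^{-\nu/128}.$$
Every exceptional zero then has $|t-\gamma|\ge2x$. Hence $|s-\rho|^2\gg x^2+(t-\gamma)^2$ for all $\rho$ and all $s\in s_t+xD_{3/4}$.

Selberg's unconditional identity [Ti, Theorem 14.20] gives
$$-\frac{\zeta'}{\zeta}(s)=\sum_n\frac{\Lambda_X(n)}{n^s}-\frac1{\log X}\sum_\rho\frac{X^{\rho-s}-X^{2(\rho-s)}}{(s-\rho)^2}+O(1/T).$$
Since $X^2\le T^{1/8}$, the zeros contribute $O(e^{-\sqrt\nu/8}\Sigma_1+\Sigma_2)$ to $F_x$. This proves (i).

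We have $x^2\sum_p(\log p)^2p^{-1-x/2}\ll1$. By (2.2), the primes contribute $O(1)$ in $L^q$ to the polynomial in (i), at each point of $D_{3/4}$. Prime squares contribute $O(x)$ in $L^q$, again by (2.2), and higher powers contribute $O(x)$ trivially. Now (2.3) and Markov's inequality give (ii).

For (iii), put $s_0=s_t+x$ and let $\xi$ be the completed zeta function. By (ii) and Stirling's formula, $(\xi'/\xi)(s_0)\ll L$. Also
$$\Re\frac{\xi'}{\xi}(s_0)=\sum_\rho\frac{\frac12+x-\beta}{|s_0-\rho|^2}.$$
Exceptional zeros satisfy $|\frac12+x-\beta|\ll xT^{(\beta-1/2)/8}$, so they contribute $O(\Sigma_2/x)=O(L)$. For the other zeros the numerator is at least $7x/8$. It follows that $x^2\sum_\rho|s_0-\rho|^{-2}\ll\nu$.

Hadamard's product gives
$$\frac{\xi(s)}{\xi(s_0)}=\exp\Big((s-s_0)\frac{\xi'}{\xi}(s_0)\Big)\prod_\rho(1+w_\rho)e^{-w_\rho},\qquad w_\rho=\frac{s-s_0}{s_0-\rho}.$$
Since $|(1+w)e^{-w}|\le e^{|w|^2/2}$ for every complex $w$, this is at most $e^{O(\nu)}$ in modulus. Stirling's formula completes the proof. ∎

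**Lemma 4.** *Let $d\le M$ be positive integers and $2\le P\le T^{1/(8M^{10})}$. For primes $p\le P$, let $v_p\in\mathbb C^d$ satisfy $\sum|v_p|^2\le M$ and $|v_p|\le e^{-M^2}$. Then $t$ can be coupled with independent standard complex Gaussians $g_p$ so that, with probability $1-O(e^{-M/2})$, the vectors*
$$U=\sum v_pp^{-it},\qquad U^*=\sum v_pg_p$$
*differ by at most $1/M$ in every coordinate.*

*Proof.* Assume $M$ is large. For $|\omega|\le M^4$, write $\Re\langle U,\omega\rangle=\Re\sum b_pp^{-it}$. Then $\sum|b_p|^2\le M^9$ and $|b_p|\le M^4e^{-M^2}$.

Expand $\exp(i\Re\langle U,\omega\rangle)$ to degree $2n-1$, where $n=M^{10}$. By (2.2), the expected remainder is $\ll n!M^{9n}/(2n)!\le M^{-n}$. The same bound holds if the $p^{-it}$ are replaced by independent uniform variables on the unit circle.

For distinct positive integers $a,b$ we have $\mathbb E(a/b)^{it}\ll\max(a,b)/T$. So this replacement changes each moment of order less than $2n$ by $O(P^{4n}/T)=O(2^{-4n})$. Therefore, with $J_0$ the Bessel function,
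$$\mathbb Ee^{i\Re\langle U,\omega\rangle}=\prod_pJ_0(|b_p|)+O(2^{-n})=\prod_pe^{-|b_p|^2/4}+O\Big(2^{-n}+\sum|b_p|^4\Big).$$
The characteristic functions of $U$ and $U^*$ thus differ by $O(e^{-M^2})$ for $|\omega|\le M^4$.

Add to each vector $M^{-2}$ times an independent standard complex Gaussian vector. This multiplies the characteristic functions by $\exp(-|\omega|^2/(4M^4))$. By Fourier inversion, the resulting densities differ everywhere by $O(e^{-M^2}(8\pi M^4)^d)$.

The polydisc of radius $M$ has volume $(\pi M^2)^d$, and it contains the perturbed $U^*$ with probability $1-O(e^{-M/2})$. So the perturbed laws have total variation distance $O(e^{-M/2})$. Couple the perturbed vectors to be equal outside an event of this probability. Each coordinate of each perturbation exceeds $1/(2M)$ with probability $e^{-M^2/4}$, which proves the lemma. ∎

**Proposition 5.** *Let $R$ be a positive integer, and let $\mathcal X\subset[R^{50}/L,R^{-50}]$ have at most $R$ elements. Then $t$ and $G$ can be coupled so that, with probability $1-O(R^{-A})$,*
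$$|F_x-G_x|_{1/2}\le1/R\qquad\text{for all }x\in\mathcal X.$$

*Proof.* For $x\in\mathcal X$, put $Y=\exp(x^{-1/2})$ and
$$a_{p,x}(z)=\mathbf 1_{p>Y}\,x\Lambda_X(p)p^{-1/2-xz}.$$
The primes $p\le Y$ and the higher prime powers contribute $O(x\log Y)=O(R^{-25})$ in $L^q$ to the polynomial in Lemma 3(i). Hence, with probability $1-O(R^{-A})$,
$$\Big|F_x-\sum_pa_{p,x}\,p^{-it}\Big|_{1/2}\le R^{-2}.\tag{3.1}$$

Partition $(0,\infty)$ into consecutive intervals $I_p$ with $\int_{I_p}v\,dv=(\log p)^2/p$. Mertens' estimate gives $v=\log p+O(1)$ on $I_p$. The variables
$$g_p=\frac{\sqrt p}{\log p}\int_{I_p}\sqrt v\,dB(v)$$
are independent standard complex Gaussians.

For $z\in D_{3/4}$, the variance of $G_x(z)-\sum a_{p,x}(z)g_p$ is
$$\ll x^2\log^2Y+x^4\int_0^\infty ve^{-vx/2}\,dv+x^2\int_{\log X-O(1)}^\infty ve^{-vx/2}\,dv\ll R^{-50}.$$
The three terms come from $p\le Y$, $Y<p\le X$ and $p>X$. Thus, with probability $1-O(R^{-A})$,
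$$\Big|G_x-\sum_pa_{p,x}\,g_p\Big|_{1/2}\le R^{-2}.\tag{3.2}$$

Write $a_{p,x}(z)=\sum_jc_{p,x,j}(4(z-1)/3)^j$. Parseval's identity gives
$$\sum_{p,j}|c_{p,x,j}|^2\ll1,\qquad\sum_j|c_{p,x,j}|^2\ll Y^{-1/2}\le e^{-R^{25}/2}.$$
In the sums over $p$ in (3.1) and (3.2), the terms with $j\ge R$ contribute a function whose supremum on $D_{1/2}$ has $L^q$ norm $O((2/3)^R)$.

Apply Lemma 4 with $M=R^2$ and $v_p=(c_{p,x,j})_{x\in\mathcal X,\,0\le j<R}$. This is allowed because $X^2\le T^{2R^{-25}}$. Then sample $B$ from its conditional law given the $g_p$. With probability $1-O(R^{-A})$, the two truncated Taylor series differ by at most $3R^{-2}$ on $D_{1/2}$, for every $x$. A union bound over $\mathcal X$ for the other errors finishes the proof. ∎

We often need only one scale $x\in[1/L,1]$. In that case put
$$Q=\min(xL,1/x),\qquad R=\lfloor Q^{1/50}\rfloor,$$
and build $H_k$ from $G_x$. We have $|G_x|_{1/2}\le\log R$ with probability $1-O(R^{-A})$. Proposition 5, Cauchy's estimates and Lemma 2(a) therefore give, with probability $1-O(Q^{-A})$,
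$$|F_x-G_x|_{1/2}\le1,\qquad|h_{k,x}-H_k|_{1/3}\le R^{-1/2},\qquad|H_k|_{1/4}\ge2R^{-1/2}.\tag{3.3}$$

## 4. Moments of local zero counts

Put $V_k(\nu)=\mathcal V(\zeta^{(k)};\{|s-s_t|\le2\nu/L\})$.

**Proposition 6.** *Fix $k\ge0$.*

(a) *There is $C=C(k)$ such that, for $1\le\nu\le\sqrt L$,*
$$\mathbb P(V_k(\nu)>C\nu)\ll\nu^{-A},\qquad\|V_k(\nu)\|_q\ll\nu.$$

(b) *Uniformly for $1/L\le x\le\sigma_*-\frac12$,*
$$\big\|\mathcal V(\zeta^{(k)};s_t+xD_{1/4})\big\|_q\ll1.$$

*Proof.* (a) Take $x=\nu/L$, so that $Q=\nu$. Work on the event where (3.3) and the conclusions of Lemma 3 hold, and put
$$f(s)=x^k\zeta^{(k)}(s)/\zeta(s_t+x).$$
By Lemma 3(iii) and Cauchy's estimates, $|f|\le e^{O(\nu)}$ on $|s-s_t|\le3x$.

By Lemma 3(ii), $|\zeta(s)|\ge e^{-\sqrt\nu}|\zeta(s_t+x)|$ on $s_t+xD_{1/4}$. By (3.3), $|h_{k,x}|_{1/4}\ge R^{-1/2}$. So $|f|\ge e^{-O(\nu)}$ somewhere in $|s-s_t|\le2x$. Lemma 1 gives $V_k(\nu)\ll\nu$ on this event, proving the first assertion.

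Since $V_k$ is increasing,
$$\mathbb P(V_k(\nu)>C\lambda)\ll\lambda^{-A}\qquad(\nu\le\lambda\le\sqrt L).$$
By (2.4), $V_k(\nu)\ll L$ always. As $A$ is arbitrary, the tail bound extends to all $\lambda\ge\nu$. This proves the moment bound.

(b) Write $V$ for the variable in question, and $b=\sigma_*-\frac12$. We first prove a crude bound. Consider the discs $K\subset K'$ centred at $\sigma_*+it$ with radii $b-x/2$ and $b-x/4$. The smaller one contains $s_t+xD_{1/4}$, and $\max_K|\zeta^{(k)}|\gg1$.

For $u>0$ we have $\mathbb E|\zeta(s_t+u)|^2\ll1+1/u$ [Ti, Theorem 7.2(A)]. Cauchy's estimates then give $\mathbb E\max_{K'}|\zeta^{(k)}|^2\ll x^{-2k-3}$. In Lemma 1 we therefore have $\delta\gg x$ and $\|J\|_q\ll1/x$, so $\|V\|_q\ll x^{-4}$.

This settles $x\ge1$. For $x\le1$, use this bound when $x\ge L^{-1/2}$ and part (a) otherwise. In both cases $\|V\|_{2q}\ll Q^4$. By Cauchy–Schwarz, the event where (3.3) fails contributes $O(1)$ to $\|V\|_q$.

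When (3.3) holds, Lemma 1 gives
$$V\le\mathcal V(h_{k,x};D_{1/4})+|F_x|_{1/4}\ll1+\log\frac{|H_k|_{1/3}}{|H_k|_{1/4}}+|G_x|_{1/2}.$$
The right side has bounded moments by Lemma 2(a). ∎

We next treat the left of the critical line. Recall that $\zeta'$ has no nonreal zeros in $\sigma\le0$ [LM].

**Lemma 7.** (a) *The change of $\arg(\zeta'/\zeta)$ along any subsegment of $[-1+it,\ s_t+1/L]$ has $L^q$ norm $O(1)$.*

(b) *For $1\le\nu\le\sqrt L$, there are $O(\nu^{-A}TL)$ zeros of $\zeta'$ with $T<\gamma'\le2T$ and $\beta'\le\frac12-\nu/L$.*

*Proof.* Let $4\le\lambda\le\sqrt L$, and apply Lemma 3(ii) at each $x=(4/3)^j\lambda/L\le4$ with $j\ge0$. With probability $1-O(\lambda^{-A})$, we get $|\zeta'/\zeta|\le L/2$ throughout
$$\tfrac12+\lambda/L\le\sigma\le2,\qquad|\Im s-t|\le1/L.$$
The functional equation gives $(\zeta'/\zeta)(s)=-L-\overline{(\zeta'/\zeta)(1-\bar s)}+O(1)$. So on the same event
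$$\Re\frac{\zeta'}{\zeta}(s)<0\qquad\text{for }-1\le\sigma\le\tfrac12-\lambda/L,\quad|\Im s-t|\le1/L.\tag{4.1}$$

The change of argument in (a) is then at most $\pi+V_0(\lambda)+V_1(\lambda)$. Also, the number $n$ of zeros of $\zeta'$ with $\beta'\le\frac12$ and $|\gamma'-t|\le1/L$ is at most $V_1(\lambda)$. Both quantities are always $O(L)$, so both have bounded moments, as in Proposition 6(a). This proves (a).

By (4.1), a zero counted by $n$ can have $\beta'\le\frac12-\nu/L$ only on an event of probability $O(\nu^{-A})$. By Cauchy–Schwarz, the expected number of such zeros is $O(\nu^{-A})$. Each zero is counted for a set of $t$ of length $2/L$, apart from $O(L)$ zeros near the endpoints. This gives (b). ∎

## 5. Proof of Theorem 1 and the Corollary

Let
$$\mathcal B=\{1<\Re z\le9/8,\ |\Im z|\le1/8\}\subset D_{1/4}.$$
For $1/L\le x\le1$, let $n$ count the zeros of $\zeta^{(k)}$ in $s_t+x\mathcal B$, and let $n^*$ count those of $H_k$ in $\mathcal B$.

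By (3.3), Lemma 2(b) and Rouché's theorem, $n=n^*$ outside an event of probability $O(R^{-1/4})$. Both variables have bounded second moments, by Proposition 6(b) and Lemma 2(a). Hence, with $c=1/400$,
$$\mathbb En=\mathbb En^*+O(R^{-1/8})=\frac{k}{8\pi}\Big(1-\frac89\Big)+O(Q^{-c}).$$
The number of zeros of $\zeta^{(k)}$ with ordinate in $(T,2T]$ and real part in $(\frac12+x,\frac12+\frac98x]$ is therefore
$$\frac{4T}{x}\,\mathbb En+O(L)=\frac{kT}{2\pi}\Big(\frac1x-\frac8{9x}\Big)+O\Big(\frac Tx\big((xL)^{-c}+x^c\big)\Big).$$

Sum this over the scales $(9/8)^jx\le1$. By Proposition 6(b), the remaining scales up to $\sigma_*-\frac12$ contribute $O(T)$, and there are no zeros beyond $\sigma_*$. This proves the formula for ordinates in $(T,2T]$.

For $x\ge2/\log T$, sum over dyadic intervals down to height $\sqrt T$. There are $O(\sqrt T\log T)$ zeros below that height. For $x<2/\log T$, the theorem follows from the trivial bound $O(T\log T)$.

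The Corollary follows on taking $x=\nu/\log T$ and summing Lemma 7(b) dyadically. ∎

## 6. Proof of Theorem 2

### Reduction to a winding number

Suppose $t$ is not an ordinate of a zero of $\zeta\zeta'$. Let $W(t)$ be the change of $\arg(\zeta'/\zeta)$ along the segment from $\sigma_*+it$ to $-1+it$.

Apply the argument principle to $\zeta'/\zeta$ in the rectangle $-1\le\sigma\le\sigma_*$, between a fixed height and $t$. The right side contributes $-t\log2+O(1)$. The left side contributes $O(1)$, since $\Re(\zeta'/\zeta)<0$ there at large heights. With the Riemann–von Mangoldt formula, this gives
$$E_1(t)=S(t)+\frac{W(t)}{2\pi}+O(1).\tag{6.1}$$

### Transfer to the model

Put $\ell=\log L$ and
$$R=\lceil e^{(\log\ell)^2}\rceil,\qquad n=\lfloor5(\ell-100\log R)\rfloor,\qquad x_j=R^{-50}e^{-j/5}.$$
Apply Proposition 5 with $\mathcal X=\{x_0,\dots,x_{n-1}\}$. Let $I=[e^{-1/5},1]\subset D_{1/4}$. Put $\alpha_j=\int_I\Im G_{x_j}(z)\,dz$, and let $\theta_j$ be the change of $\arg G_{x_j}$ from $1$ to $e^{-1/5}$. We claim that
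$$\Big\|\pi S(t)-\sum_{j<n}\alpha_j\Big\|_q+\Big\|W(t)-\sum_{j<n}\theta_j\Big\|_q\ll\log R=o(\sqrt\ell).\tag{6.2}$$

The intervals $[1/L,x_n]$ and $[x_0,\sigma_*-\frac12]$ are covered by $O(\log R)$ discs $xD_{1/4}$. By Proposition 6 and Lemma 7(a), we may therefore restrict the changes of argument defining $\pi S$ and $W$ to $s_t+[x_n,x_0]$, at a cost of $O(\log R)$ in $L^q$.

By Proposition 5 and Lemma 2(b), with probability $1-O(nR^{-1/2})$ we have
$$|F_{x_j}-G_{x_j}|\le1/R\quad\text{and}\quad|G_{x_j}|>2/R\qquad\text{on }I,\text{ for all }j<n.$$
The quotient $-(\zeta'/\zeta)(s_t+x)/G(x)$ then stays within $1/2$ of $1$ on $[x_n,x_0]$. So the two winding angles differ by $O(1)$. Also, the change of $\arg\zeta$ equals $\sum_j\int_I\Im F_{x_j}$, which differs from $\sum\alpha_j$ by at most $n/R$.

All these quantities have $L^{2q}$ norm $O(n)$, by Proposition 6(b) and Lemma 2(a). Since $R$ exceeds every fixed power of $n$, the exceptional event contributes $o(1)$. This proves (6.2).

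### The covariance

The process $g(u)=2e^{-u}G(e^{-u})$ is stationary, with covariance
$$r(u)=\operatorname{sech}^2(u/2).$$
The sum $\sum\alpha_j$ is the integral of $\frac12\Im g$ over an interval of length $n/5\sim\ell$. Hence
$$\operatorname{Var}\sum\alpha_j\sim\frac\ell8\int_{\mathbb R}r(u)\,du=\frac\ell2.$$

The sum $\sum\theta_j$ is the winding angle of $g$ over the same interval. We use a result of Buckley and Feldheim [BF, Theorem 1 and Remark 1.3]. For a nonconstant stationary complex Gaussian process with smooth real covariance $r$ and $r(0)=1$, the variance of the winding angle per unit length tends to $\int_{\mathbb R}r'^2/(1-r^2)$, provided this is finite. Substituting $v=\tanh(u/2)$, we obtain
$$\int_{\mathbb R}\frac{r'(u)^2}{1-r(u)^2}\,du=4\int_0^1\frac{1-v^2}{2-v^2}\,dv=2\kappa.$$
Thus $\operatorname{Var}\sum\theta_j\sim2\kappa\ell$.

The symmetry $g\mapsto\bar g$ shows that each $\alpha_j$ and $\theta_j$ has mean zero. The symmetry $g\mapsto-g$ negates $\alpha_j$ and fixes $\theta_j$, so the two sums are uncorrelated.

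### Asymptotic normality

Fix real $a,b$. The variables $Y_j=a\alpha_j+b\theta_j$ have bounded moments. Put $\tau=(\log n)^2$, and let $\widetilde Y_j$ be the conditional expectation of $Y_j$ given the increments of $B$ on $[e^{-\tau}/x_j,\ e^\tau/x_j]$.

Resample $B$ outside that interval, and let $Y_j^*$ be the resulting copy of $Y_j$. By (2.3), the supremum on $I$ of the change in $G_{x_j}$ has $L^q$ norm $O(e^{-\tau})$. By this and Lemma 2(b), outside an event of probability $O(e^{-\tau/8})$ the change is at most $e^{-\tau/2}$ and $\min_I|G_{x_j}|\ge e^{-\tau/4}$. In that case $Y_j-Y_j^*\ll e^{-\tau/4}$. Jensen's inequality and Cauchy–Schwarz now give
$$\|Y_j-\widetilde Y_j\|_q\le\|Y_j-Y_j^*\|_q\ll e^{-\tau/(16q)}\ll n^{-A}.$$

So we may replace $\sum Y_j$ by $\sum\widetilde Y_j$. Families of the $\widetilde Y_j$ whose indices are separated by more than $10\tau$ are independent. The cumulant of order $d$ of their sum is therefore $O_d(n\tau^{d-1})$, which is $o(n^{d/2})$ for $d\ge3$.

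It follows that every moment of $\ell^{-1/2}\sum Y_j$ tends to that of a centred Gaussian with variance $a^2/2+2\kappa b^2$. Since $a,b$ are arbitrary, (6.1) and (6.2) prove Theorem 2. ∎

By Lemma 7(a), $\arg(-2^{s_t}\zeta'(s_t))$ differs from $\pi S+W$ by $O(1)$ in $L^q$. This gives the assertion following Theorem 2.

## 7. Proof of Theorem 3

The limiting function below is closely related to those in [CNN, Sod]. Proposition 6 and Theorem 1 supply the uniform integrability and tightness needed to count its zeros.

### Local convergence

Put
$$\phi_T(z)=\frac1L\frac{\zeta'}{\zeta}\Big(s_t+\frac zL\Big),\qquad\phi_N(z)=\frac d{dz}\log p_N(e^{-z/N}).$$
Let $\Xi$ be $2\pi i$ times the sine process. The poles of $\phi_T$ converge to $\Xi$ by hypothesis. The same is classical for $\phi_N$.

For either family and fixed $\nu$, Hadamard's product gives, locally uniformly,
$$\phi_\bullet(z)=\phi_\bullet(\nu)+\Psi_\nu(z)+o(1),\qquad\Psi_\nu(z)=\sum_w\Big(\frac1{z-w}-\frac1{\nu-w}\Big).\tag{7.1}$$
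Here $w$ runs over the poles, restricted to the points $L(\rho-s_t)$ in the case of $\zeta$.

In the limit, the terms with $|\Im w|>K$ contribute $O(1/K)$ to $\mathbb E\sum|w|^{-2}$. By (2.1), a pole with $|\Im w|\le K<|\Re w|$ occurs with probability $O(Ke^{-K/4})$. So the tails of the sum are negligible, and $\Psi_\nu$ converges in distribution to the corresponding sum $\Psi_\nu^\Xi$. We use locally uniform convergence in the spherical metric.

Lemma 3(ii) gives $|\phi_T(\nu)|\le\nu^{-1/2}$ with probability $1-O(\nu^{-1})$. The same holds for $\phi_N$: if $\mathsf U$ is the random matrix, then
$$\mathbb E|\phi_N(\nu)|^2=N^{-2}\sum_{j\ge1}e^{-2j\nu/N}\,\mathbb E|\operatorname{Tr}\mathsf U^j|^2\le\frac1{4\nu^2},$$
since $\mathbb E|\operatorname{Tr}\mathsf U^j|^2=\min(j,N)$.

By (7.1), the constant $\Psi^\Xi_\nu-\Psi^\Xi_{2\nu}$ is thus at most $2\nu^{-1/2}$ in modulus with probability $1-O(\nu^{-1})$. Borel–Cantelli shows that $\phi=\lim_j\Psi^\Xi_{2^j}$ exists almost surely. Letting $\nu\to\infty$ in (7.1), we see that both $\phi_T$ and $\phi_N$ converge in distribution to $\phi$.

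Since $\Xi$ is simple, multiple zeros of $\zeta$ occur in a fixed rescaled window with probability $o(1)$. Hurwitz's theorem shows that the rescaled zeros of $\zeta'$ and of $p_N'$ converge in distribution to the zeros of $\phi$.

### Convergence of the horizontal laws

For $\zeta'$, the counts in bounded windows have bounded second moments by Proposition 6(a).

For $p_N'$ we adapt the argument of Zhang [Zh] and Ge [Ge]. The function $Zp_N'/(Np_N-Zp_N')$ is a Blaschke product whose zeros are $0$ and the zeros of $p_N'$. It equals $-1$ exactly at the eigenvalues. Its argument therefore increases by at most $2\pi(j+1)$ on an arc containing $j$ eigenvalues. Each zero within $K/N$ of $1$ contributes $\gg1$ to this increase on the arc $|\arg Z|\le2K/N$. The number of eigenvalues on that arc has bounded second moment, so the number of these zeros does too.

Expected counts therefore converge. Averaging vertically, both of the following measures converge vaguely to one measure $\mu$:

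- the empirical law of $(\beta'-\frac12)L$ for $T<\gamma'\le2T$;
- the expected empirical law of $-N\log|Z|$ over the zeros of $p_N'$.

Here $\mu(da)\,db/(2\pi)$ is the mean density of the zeros $a+ib$ of $\phi$. The first family is tight, by Theorem 1 and Lemma 7(b). So $\mu$ is a probability measure and both convergences are weak. Dyadic summation gives the same limit for $0<\gamma'\le T$.

### Properties of the limit

The sine process is ergodic, so $\sum_w\nu/|\nu-w|^2\to\frac12$ almost surely. Hence
$$\Re\phi(z)=-\frac12+\sum_{w\in\Xi}\frac{\Re z}{|z-w|^2}.\tag{7.2}$$
This gives $\mu((-\infty,0])=0$.

We use the following fact [Bu]. Given the sine process outside a bounded interval and the number of points inside, the inside points have a joint density that is positive almost everywhere.

*There are no atoms.* Fix $a>0$. Choose a point $ib$ of $\Xi$ uniformly from a bounded interval, if there is one, and condition on all other points. Then $b$ has a density, and
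$$\phi(z)=\frac1{z-ib}+\psi(z),$$
where $\psi$ is fixed. A zero on $\Re z=a$ must satisfy
$$a|\psi(z)|^2+\Re\psi(z)=0,\qquad ib=z+1/\psi(z).$$

The left side of the first equation is real analytic on the line. Almost surely $\Xi$ has unit intervals with arbitrarily many points, by ergodicity and positivity of its correlation functions. So (7.2) shows that $\Re\psi>0$ somewhere on the line. The first equation therefore has only countably many solutions, and these allow only countably many $b$. This event has probability zero. Enlarging the interval gives $\mu(\{a\})=0$.

*There is mass near zero.* Condition instead on all but two points $w_1,w_2$, and write $\phi=(z-w_1)^{-1}+(z-w_2)^{-1}+\psi$. As $w_1,w_2$ approach a point $ib$ where $\psi$ is regular,
$$(z-w_1)(z-w_2)\phi(z)\to(z-ib)\big(2+(z-ib)\psi(z)\big).$$
By Hurwitz's theorem, $\phi$ has a zero within $\varepsilon$ of $ib$ with positive conditional probability. So $\mu((0,\varepsilon])>0$ for every $\varepsilon>0$.

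Finally, $\mu$ has unbounded support by the Corollary. Taking $m(\nu)=\mu((-\infty,\nu])$ proves the theorem. ∎

## 8. Proof of Theorem 4

Assume RH. Take $t=T$, which we may suppose is not an ordinate of a zero of $\zeta\zeta'$. Put
$$\Phi=1+\sup_{T/2\le u\le2T}|S(u)|,\qquad\ell=\log L,\qquad x=\sqrt{\ell/L}.$$
By (6.1), it suffices to show that $W\ll\Phi+xL+\ell/x$.

The segment from $\sigma_*+it$ to $s_t+x$ contributes $O(\ell/x)$, by [Ak, Lemma 2.3]. The segment to the left of $s_t$ contributes at most $\pi$, since $\Re(\zeta'/\zeta)<0$ there. It remains to treat $[s_t,s_t+x]$.

Apply the maximum principle to $\arg\zeta$ in $\frac12<\sigma<2$, $T/2<\Im s<2T$. The horizontal sides, where $\arg\zeta\ll L$, have exponentially small harmonic measure from points near height $T$. So $\arg\zeta\ll\Phi$ for $\sigma>\frac12$ and $|\Im s-T|\le1$. The gradient estimate for harmonic functions gives $|F_x|_{1/4}\ll\Phi$.

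The proof of Lemma 3(iii), now with no exceptional zeros, yields
$$|\zeta(s)|\le e^{O(\Phi+xL)}|\zeta(s_t+x)|\qquad(|s-s_t|\le4x).$$
Also $|\zeta(s)|\ge e^{-O(\Phi)}|\zeta(s_t+x)|$ on $s_t+xD_{1/4}$.

Consider the disc with centre $\sigma_*+it$ and radius $\sigma_*-\frac12-x/2$. We have $\zeta'/\zeta\ll L^2$ on it, and $|\zeta'/\zeta|\gg1$ at its centre. Its Green function with pole at $s_t+x$ is $O(1)$ on the boundary of $s_t+xD_{1/4}$ and is $\gg x$ at the centre. So the small disc has harmonic measure $\gg x$ from the centre. The two-constants theorem gives
$$\max_{s_t+xD_{1/4}}|\zeta'/\zeta|\ge e^{-O(\ell/x)}.$$

Now apply Lemma 1 to $\zeta$ and $\zeta'$ on the discs of radii $2x$ and $3x$ about $s_t$. Both arguments change by $O(\Phi+xL+\ell/x)$ on the remaining segment. ∎
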